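\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{Def}{Definition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ga}{\varGamma}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Rearrangements and the uncentered maximal operator]{Rearrangements on $\R^n$ and the norm of the uncentered maximal operator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf Abstract:} We prove that the uncentered Hardy--Littlewood maximal operator $M$ over Euclidean balls satisfies $(M\phi)^\#\le C\,M(\phi^\#)$, where $\#$ denotes symmetric decreasing rearrangement and $C$ does not depend on the dimension. This determines the norm of $M$ on $L^p(\R^n)$ up to an absolute factor, for all $n$ and all $1<p<\infty$. It is comparable to $a^{-1}\big(4a^a(1+a)^{-1-a}\big)^{n/2}$, where $a=1-1/p$. So the lower bound of Grafakos and Montgomery-Smith gives the true order of growth.

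\section{Introduction}

The maximal theorem of Hardy and Littlewood \cite{HL} was first proved as a statement about rearrangements. On the line, the one-sided maximal function has the largest distribution when the function is arranged in decreasing order, and the best $L^p$ bound then follows from Hardy's inequality.

Here we look for a statement of this kind on $\R^n$ which stays accurate when $n$ is large. We consider the uncentered maximal operator
\[
M\phi(x)=\sup_{B\ni x}\frac1{|B|}\int_B|\phi|,
\]
where $B$ runs over the open Euclidean balls. We write
\[
\phi^*(t)=\inf\{\lambda\ge0:|\{|\phi|>\lambda\}|\le t\},\qquad \phi^\#(x)=\phi^*(v_n|x|^n),
\]
where $v_n$ is the volume of the unit ball, and we put $p'=p/(p-1)$.

The classical rearrangement estimate is due to F.~Riesz, Wiener and Herz (see \cite[Chapter 3]{BS}).\medskip

\noindent
{\bf Theorem A.} {\em There are positive constants $c_n$, $C_n$, depending only on $n$, such that for all $\phi$ and all $t>0$
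\[
\frac{c_n}t\int_0^t\phi^*(u)\,du\le (M\phi)^*(t)\le\frac{C_n}t\int_0^t\phi^*(u)\,du.
\]}

The characteristic function of a ball shows that $c_n\le1$ and $C_n\ge2^n$. Thus Theorem A leaves a gap which is exponential in $n$. On the line, Grafakos and Montgomery-Smith \cite{GM} computed the norm of $M$.\medskip

\noindent
{\bf Theorem B.} {\em For $1<p<\infty$, the norm of $M$ on $L^p(\R)$ is the positive root of $(p-1)x^p-px^{p-1}-1=0$.}\medskip

In higher dimensions they obtained a lower bound. For $x\ne0$ let $D_x$ be the open ball which has the segment $[0,x]$ as a diameter. Put
\begin{equation}\label{eq:A}
A_{n,p}=\frac1{|D_{e_1}|}\int_{D_{e_1}}|y|^{-n/p}\,dy,\qquad
\gamma_p=\bigg(\frac{4\,(1/p')^{1/p'}}{(1+1/p')^{1+1/p'}}\bigg)^{1/2}.
\end{equation}

\noindent
{\bf Theorem C} (\cite{GM}){\bf .} {\em For $1<p<\infty$, the norm of $M$ on $L^p(\R^n)$ is at least $A_{n,p}$, and $A_{n,p}^{1/n}\to\gamma_p>1$ as $n\to\infty$.}\medskip

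The upper bounds known to us are exponentially larger. The operator $M$ is at most $2^n$ times the centered maximal operator. The weak type $(1,1)$ constant of the latter is $O(n)$ by Stein and Str\"omberg \cite{SS}, and $O(\sqrt n\log n)$ by recent work of Spector and Stockdale \cite{SpS}. Interpolation then bounds the norm of $M$ by $O\big(p'(2^n\sqrt n\log n)^{1/p}\big)$. Since $M$ has weak type $(1,1)$ constant at least $2^n$, no improvement at that endpoint can lower the base $2^{1/p}$. But $\gamma_p<2^{1/p}$ for $1<p<\infty$; for example $\gamma_2=1.240\ldots$. So even the exponential rate of growth of the norm was left open.

A related rearrangement theorem is due to Nikolidakis and Melas \cite{NM}.\medskip

\noindent
{\bf Theorem D.} {\em If a weight $\phi$ on $[0,1]^n$ satisfies $\frac1{|Q|}\int_Q\phi^p\le c\big(\frac1{|Q|}\int_Q\phi\big)^p$ on all dyadic cubes $Q$, where $p>1$, then $\phi^*$ satisfies the same inequality on all intervals $(0,t]$, $t\le1$, with constant $2^nc-2^n+1$.}\medskip

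Their proof encloses a level set of the dyadic maximal function in a set $\Ga$ on which the average is \emph{exactly} equal to the level. It then compares $\Ga$ with the set on which the function is largest. A set with exact average also appears in our argument for the family of all balls. We prove the following.\medskip

\noindent
{\bf Theorem 1.} {\em There is an absolute constant $C$ such that for every $n\ge1$, every measurable $\phi$ on $\R^n$ and every $x\ne0$,
\begin{equation}\label{eq:main}
(M\phi)^\#(x)\le\frac{C}{|D_x|}\int_{D_x}\phi^\#(y)\,dy\le C\,M(\phi^\#)(x).
\end{equation}}

It follows that, with absolute constants $c,C>0$,
\[
c\,p'\gamma_p^{\,n}\le\|M\|_{L^p(\R^n)\to L^p(\R^n)}\le C\,p'\gamma_p^{\,n}\qquad(n\ge1,\ 1<p<\infty).
\]
This is Corollary \ref{cor:norm} in the last section. We do not find the exact value of the norm for $n\ge2$, and we make no attempt to optimize $C$.

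In \cite{NM} the set $\Ga$ is obtained by filling out the stopping cubes inside their fathers. Balls have no fathers, and we obtain it from an obstacle problem instead. This construction is the partial balayage of Sakai and Gustafsson \cite{Sa1,GS}. Sakai \cite{Sa2} studied which balls such a set must contain, and partial balayage is applied to the centered maximal operator in \cite{SpS}. By duality, the exact average property produces a weight on any finite family of balls, which imitates the uniform distribution on the balls $D_x$, $|x|=1$. This step alone gives (\ref{eq:main}) with $C\sqrt n$ in place of $C$. The larger part of the proof removes the factor $\sqrt n$, by showing that the boundaries of the weighted balls rarely accumulate near one point.

We also use some familiar devices. The separation of scales in Lemma \ref{lem:weight} follows \cite{SS} and \cite{NT}. Ordering sets by size in order to control their overlap is in the spirit of C\'ordoba and Fefferman \cite{CF}. A lower bound on the second derivative of the logarithm of a density was used to prove anti-concentration by Eldan and Lee \cite{EL}, and Lemma \ref{lem:slab} rests on an elementary form of that principle.

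\section{Preliminaries}

The letters $c,C$ denote positive absolute constants which may change from line to line. Let $\tau(b)$ be the normalized surface measure of the cap $\{\theta\in S^{n-1}:\theta_1>b\}$. Set
\[
w(u)=2^n\tau(u^{1/n}),\qquad \alpha(u)=\int_0^uw(v)\,dv\qquad(0\le u\le\infty).
\]
Since $D_{e_1}=\{\rho\theta:0<\rho<\theta_1\}$, polar coordinates give, for every measurable $g\ge0$ on $(0,\infty)$,
\begin{equation}\label{eq:polar}
\frac1{|D_x|}\int_{D_x}g(v_n|y|^n)\,dy=\int_0^1g(tu)w(u)\,du,\qquad t=v_n|x|^n.
\end{equation}
In particular $w$ is a non-increasing probability density on $(0,1)$, and $\alpha(b^n)$ is the proportion of $D_{e_1}$ which lies in $B(0,b)$.

As $\phi^*$ and $w$ are both non-increasing, $\int_0^1\phi^*(tu)w(u)\,du\ge\frac1t\int_0^t\phi^*$. So for $n\le2$ the first inequality in (\ref{eq:main}) follows from Theorem A. The second one holds for all $n$ because $x\in\partial D_x$. Until the end of the proof of Theorem 1 we assume that $n\ge3$.

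\begin{rem}
The function $\alpha$ is concave, and half of $D_{e_1}$ lies in $B(0,2^{-1/2})$. Therefore
\begin{equation}\label{eq:alpha}
\alpha(u)\ge u\ \ (u\le1),\qquad\alpha(\lambda u)\le\lambda\alpha(u)\ \ (\lambda\ge1),\qquad\alpha(2^{-n/2})\ge\tfrac12.
\end{equation}
For $0<b^2\le\frac12$ we also have
\begin{equation}\label{eq:cap}
\alpha(b^n)\ge c\,\kappa\Lambda b^n,\qquad\text{where}\quad \kappa=\frac1{1+b\sqrt n},\quad\Lambda=2^n(1-b^2)^{n/2}.
\end{equation}
Indeed $\alpha(b^n)\ge2^nb^n\tau(b)$, and the density of $\theta_1$ at $s\in(0,1)$ is at least $c\sqrt n(1-s^2)^{n/2}$. It suffices to integrate this over $b\le s\le b+\kappa/(10\sqrt n)$, where $1-s^2\ge(1-b^2)(1-\frac1{2n})$.
\end{rem}

\begin{Def}
A marked ball $\beta$ is an ordered pair of distinct points $x_\beta,z_\beta$, called its poles. We denote by $B_\beta$ the open ball with diameter $[x_\beta,z_\beta]$, by $o_\beta$ its center and by $r_\beta$ its radius. We set
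\[
\sigma_\beta(y)=\frac{|y-x_\beta|}{2r_\beta},\qquad \xi_\beta(y)=\frac{|y-z_\beta|}{2r_\beta},\qquad
\delta_\beta(y)=\frac{r_\beta^2-|y-o_\beta|^2}{2r_\beta^2},
\]
\[
U_\beta=\{\xi_\beta<0.85\},\qquad P_\beta(y)=\frac{\one_{U_\beta}(y)}{v_n|y-x_\beta|^n}.
\]
\end{Def}

The parallelogram law gives $\sigma_\beta^2+\xi_\beta^2+\delta_\beta=1$. We also note that
\begin{equation}\label{eq:basic}
|B_\beta\cap\{\xi_\beta\le b\}|=\alpha(b^n)|B_\beta|,\qquad\text{and}\qquad
\frac1{|B_\beta|}=(2\sigma_\beta)^nP_\beta\ \text{ on }U_\beta.
\end{equation}
On $U_\beta$ we have $|y-x_\beta|\ge0.3r_\beta$. Hence, for every unit vector $\nu$,
\begin{equation}\label{eq:logP}
|\partial_\nu\log P_\beta|\le\frac{4n}{r_\beta},\qquad|\partial_\nu^2\log P_\beta|\le\frac{12n}{r_\beta^2}\qquad\text{on }U_\beta.
\end{equation}

\begin{Def}\label{def:adm}
An admissible weight is a finite family of marked balls $\beta$, together with numbers $a_\beta\ge0$, such that
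\begin{enumerate}
\item[(i)] $\sum_\beta a_\beta P_\beta\le1$ everywhere;
\item[(ii)] $\sum_\beta a_\beta|B_\beta|^{-1}\one_{B_\beta\setminus U_\beta}\le(1.3)^n$ almost everywhere;
\item[(iii)] $r_\beta\le nr_\gamma$ whenever $B_\beta\cap B_\gamma\ne\emptyset$.
\end{enumerate}
Its mass is $\sum_\beta a_\beta$.
\end{Def}

The first lemma provides the set with exact average. It belongs to classical potential theory (compare \cite{Sa1,GS,Sa2}), and we derive it from the existence theorem for the obstacle problem.

\begin{lem}\label{lem:fill}
Let $F\ge0$ be bounded and measurable, with compact support. There is a bounded open set $\Ga$ with $\int_\Ga F=|\Ga|$ such that, for all $x\notin\Ga$, all unit vectors $\nu$ and all $R>0$,
\begin{equation}\label{eq:poisson}
\int\frac{\big(2R\,\nu\cdot(y-x)-|y-x|^2\big)_+}{v_nR^2|y-x|^n}\,F(y)\,dy\le1
\end{equation}
and
\begin{equation}\label{eq:centered}
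\int_{B(x,R)}F\le2n^2|B(x,R)|.
\end{equation}
\end{lem}

\begin{proof}
Suppose that $F\le L\one_{B(0,\rho)}$, and let $D=B(0,(L+2)\rho)$. By \cite[Chapter IV]{KS} there is a function $u\ge0$ which vanishes on $\partial D$ and belongs to $W^{2,q}(D)$ for all $q<\infty$, such that $\Delta u\le1-F$ a.e.\ in $D$, with equality a.e.\ on $\Ga=\{u>0\}$. In particular $u$ is $C^1$.

Let $h\ge0$ be the even $C^1$ function on $\R$ with $h''=-L$ for $|s|<\rho$, $h''=1$ for $\rho<|s|<(L+1)\rho$, and $h=0$ for larger $|s|$. For a unit vector $\nu$, the function $v(y)=h(\nu\cdot y)$ satisfies $\Delta v\le1-F$. So $u-v$ is subharmonic on the open set $\{u>v\}\subseteq\Ga$ and vanishes on its boundary, which forces this set to be empty. As $\nu$ is arbitrary, $u=0$ outside $B(0,(L+1)\rho)$. Extend $u$ by zero. Then $\int\Delta u=0$, and $\Delta u=0$ a.e.\ on $\{u=0\}$. Thus $\int_\Ga(1-F)=0$.

Let $x\notin\Ga$, so that $u(x)=0$ and $\nabla u(x)=0$. Let $G$ be the Green function of $B=B(x+R\nu,R)$. Since $u\ge0$ on $\partial B$ and $-\Delta u\ge F-1$, for small $s>0$ we have
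\[
u(x+s\nu)\ge\int_BG(x+s\nu,y)F(y)\,dy-\frac{2Rs-s^2}{2n}.
\]
Divide by $s$ and let $s\to0$. The left side tends to $0$, and $G(x+s\nu,y)/s$ tends to the Poisson kernel $(R^2-|y-x-R\nu|^2)/(nv_nR|y-x|^n)$. Fatou's lemma gives (\ref{eq:poisson}).

If $0<|y-x|<R$, then $\nu\cdot(y-x)\ge|y-x|/\sqrt n$ for one of the $2n$ vectors $\nu=\pm e_i$. For this $\nu$, and with $\sqrt nR$ in place of $R$, the kernel in (\ref{eq:poisson}) is at least $1/(nv_nR^n)$. Adding the $2n$ inequalities gives (\ref{eq:centered}).
\end{proof}

\begin{lem}\label{lem:weight}
For every finite family of open balls with union $\Omega$ there is an admissible weight of mass at least $c|\Omega|$, all of whose balls $B_\beta$ belong to the family.
\end{lem}

\begin{proof}
We recall the well-known inequality for concentric dilates
\begin{equation}\label{eq:dilate}
\Big|\bigcup_i tB_i\Big|\le t^n\Big|\bigcup_iB_i\Big|\qquad(t\ge1).
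\end{equation}
To see it, write $B_i=B(o_i,r_i)$, and for $y\in\bigcup tB_i$ let $i(y)$ be the first index minimizing $|y-o_i|^2-t^2r_i^2$. Then $y\in tB_{i(y)}$ and $(y-y')\cdot(o_{i(y)}-o_{i(y')})\ge0$. So $y\mapsto y/t+(1-1/t)o_{i(y)}$ is an injection into $\bigcup B_i$ which multiplies measure by $t^{-n}$.

Say that a ball has generation $g\in\mathbb Z$ if its radius lies in $[n^g,n^{g+1})$. Keep only the even or only the odd generations, whichever cover more of $\Omega$. Go through these generations in decreasing order, and discard each ball that meets a retained ball $B$ of higher generation. Such a ball lies in $(1+\frac2n)B$. The retained family $\mathcal F$ has property (iii), and $|\bigcup\mathcal F|\ge|\Omega|/(2e^2)$ by (\ref{eq:dilate}).

Let $\Omega'=\bigcup_{B\in\mathcal F}(B\setminus\frac45B)$. At least a fifth of each chord of each $B\in\mathcal F$ lies in $\Omega'$. Every finite family of intervals has a subfamily with the same union and overlap at most two. Applying this on the lines parallel to $e_1$, we get $|\Omega'|\ge\frac1{10}|\bigcup\mathcal F|\ge c|\Omega|$.

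For each $B\in\mathcal F$, of radius $r$, choose a finite $\frac r{100n}$-dense subset of $\partial B$. Take all the marked balls $\beta$ with $B_\beta=B$ and $x_\beta$ in this subset, and put
\[
K_\beta=P_\beta+(1.3)^{-n}|B_\beta|^{-1}\one_{B_\beta\setminus U_\beta}.
\]
We claim that there is an absolute constant $C_1$ such that, for $F$ as in Lemma \ref{lem:fill},
\begin{equation}\label{eq:dual}
\int F<|\Omega'|\quad\Longrightarrow\quad\min_\beta\int K_\beta F\le C_1.
\end{equation}

Since $|\Ga|=\int_\Ga F<|\Omega'|$, there is a point $x'\in\Omega'\setminus\Ga$. For some $\beta$ it lies within $\frac r{100n}$ of a point $x''=x_\beta+h\nu$, where $r=r_\beta$, $\nu=(o_\beta-x_\beta)/r$ and $0\le h\le0.2r$. For $y\in U_\beta$ we have $\nu\cdot(y-x_\beta)\ge0.3r$, so $|y-x''|\le|y-x_\beta|\le3.7r$. It follows that
\[
\nu\cdot(y-x')\ge0.09r,\qquad|y-x'|\le\Big(1+\frac1{30n}\Big)|y-x_\beta|\le4r.
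\]
Thus the kernel in (\ref{eq:poisson}), taken at $x'$ with $R=200r$, is at least $P_\beta/2500$. For $y\in B_\beta\setminus U_\beta$ we have $\sigma_\beta(y)^2\le1-(0.85)^2$, so $|y-x'|<1.27r$. Now (\ref{eq:poisson}) and (\ref{eq:centered}) give
\[
\int K_\beta F\le2500+2n^2(1.27/1.3)^n\le C_1,
\]
which proves (\ref{eq:dual}).

The vectors $(\int K_\beta F)_\beta$ with $\int F<|\Omega'|$ form a convex set. By (\ref{eq:dual}) it misses the open orthant where all coordinates exceed $C_1$. A separating hyperplane gives $\lambda_\beta\ge0$ with $\sum\lambda_\beta=1$ and $\int(\sum\lambda_\beta K_\beta)F\le C_1$ for all such $F$. The numbers $a_\beta=\lambda_\beta|\Omega'|/C_1$ therefore satisfy $\sum a_\beta K_\beta\le1$ a.e. This gives (ii). It also gives (i) at every point, because $\sum a_\beta P_\beta$ is lower semicontinuous.
\end{proof}

\section{Weights on families of balls}

In the next four lemmas we fix an admissible weight and positive numbers $b,\eta$ with
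\begin{equation}\label{eq:range}
\frac{C_0}n\le b^2\le\frac12,\qquad\frac1n\le\eta\le\frac{b^2}{50}.
\end{equation}
Here $C_0\ge100$ is an absolute constant which is chosen in the proof of Lemma \ref{lem:moment}. We put $\e=10^{-5}$ and $k=\lceil3/b^2\rceil$, so that $k\le4/b^2\le4n/C_0$. We study the thin boundary layers
\[
T_\beta=\{y\in B_\beta:\ \xi_\beta(y)^2<b^2+\eta,\ \ \delta_\beta(y)<\eta\}.
\]
On $T_\beta$ we have
\begin{equation}\label{eq:onT}
\xi_\beta\le1.01b\le0.72,\qquad\delta_\beta\le0.01,\qquad\sigma_\beta^2\ge0.48.
\end{equation}
Property (i) says that $\sum a_\beta P_\beta\one_{T_\beta}\le1$. Our aim is to replace $1$ by $C\eta\sqrt n/b$, after a small part of each layer is removed.

Fix a smooth $\psi:\R\to[0,1]$ which equals $1$ on $(-\infty,0.75]$ and $0$ on $[0.8,\infty)$. Write $\widetilde P_\beta=\psi(\xi_\beta)P_\beta$.

\begin{lem}\label{lem:bern}
Let $r>0$ and $H=\sum_{r_\gamma\ge r}a'_\gamma\widetilde P_\gamma$, where $0\le a'_\gamma\le a_\gamma$. Then for every unit vector $\nu$,
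\[
|\partial_\nu H|\le C\sqrt n/r,\qquad|\partial_\nu^2H|\le Cn/r^2.
\]
\end{lem}

\begin{proof}
Fix $y$. Only those $\gamma$ with $r_\gamma\ge r$ and $\xi_\gamma(y)\le0.8$ matter, and the sums below run over these. Put $h=r/(20\sqrt n)$ and $d_\gamma=\partial_\nu\log P_\gamma(y)$. The segment with endpoints $y\pm h\nu$ lies in $U_\gamma$, so (\ref{eq:logP}) gives
\[
P_\gamma(y+h\nu)+P_\gamma(y-h\nu)\ge\tfrac2eP_\gamma(y)\cosh(hd_\gamma)\ge\tfrac1eP_\gamma(y)(1+h^2d_\gamma^2).
\]
By (i) at the two points $y\pm h\nu$, we get $\sum a_\gamma P_\gamma(y)(1+h^2d_\gamma^2)\le2e$. The first two derivatives of $\psi(\xi_\gamma)$ in the direction $\nu$ are bounded by $C/r$ and $C/r^2$. The product rule and (\ref{eq:logP}) then give
\[
h|\partial_\nu\widetilde P_\gamma(y)|+h^2|\partial^2_\nu\widetilde P_\gamma(y)|\le CP_\gamma(y)(1+h^2d_\gamma^2).
\]
Multiply by $a'_\gamma$ and sum.
\end{proof}

Let $\Sigma\subset\R^n$ be a round sphere of dimension $m$, where $2\le m\le n-1$. We say that $\beta$ is \emph{transversal} to $\Sigma$ at $y\in\Sigma$ if the projection of $o_\beta-y$ onto the tangent space of $\Sigma$ at $y$ has length at least $r_\beta/10$.

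\begin{lem}\label{lem:slab}
Suppose that $\Sigma$ has radius $R\ge\e br_\beta$, and let $H$ be as in Lemma \ref{lem:bern} with $r=r_\beta$. Let $T'$ be the set of points of $\Sigma\cap T_\beta$ at which $\beta$ is transversal to $\Sigma$. Then, with respect to surface measure,
\[
\int_{T'}e^{-kH}P_\beta\le\mu\int_\Sigma e^{-kH}\widetilde P_\beta,\qquad\text{where}\quad\mu=\frac{C_2\,\eta\sqrt n}b
\]
and $C_2\ge1$ is an absolute constant.
\end{lem}

\begin{proof}
We may assume that $T'\neq\emptyset$. Let $y_0$ be the center of $\Sigma$ and $y_0+V$ its affine hull. Write the projection of $o_\beta-y_0$ onto $V$ as $D\nu$, with $D\ge0$ and $\nu\in V$ a unit vector. Then $D\le R+r$. For a unit vector $\omega\in V$ orthogonal to $\nu$, consider the meridian
\[
y(\ell)=y_0+R\cos(\ell/R)\,\nu+R\sin(\ell/R)\,\omega,\qquad0<\ell<\pi R.
\]
Surface measure is $(R\sin(\ell/R))^{m-1}d\ell\,d\omega$. It is enough to prove the inequality on each meridian, so we fix $\omega$ and let $I=\{\ell:y(\ell)\in T'\}$.

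The tangential part of $o_\beta-y(\ell)$ has length $D\sin(\ell/R)$, and
\[
\frac d{d\ell}|y(\ell)-o_\beta|^2=2D\sin(\ell/R).
\]
So $|y(\ell)-o_\beta|^2$ is increasing. On $I$ its derivative is at least $r/5$, and its values lie in an interval of length $2\eta r^2$. Therefore
\begin{equation}\label{eq:length}
|I|\le10\eta r.
\end{equation}

Put $\rho=\e br/40$ and let $\ell_0\in I$. By transversality,
\[
R\sin(\ell_0/R)\ge\frac{Rr}{10(R+r)}\ge2\rho.
\]
For $|\ell-\ell_0|\le\rho$ we thus have $0<\ell<\pi R$ and $R\sin(\ell/R)\ge\rho$. Also $\xi_\beta(y(\ell))\le0.75$, so that $\widetilde P_\beta=P_\beta$ at $y(\ell)$. Let
\[
f(\ell)=(R\sin(\ell/R))^{m-1}e^{-kH(y(\ell))}\widetilde P_\beta(y(\ell)).
\]
We have $|y'|=1$ and $|y''|=1/R\le1/\rho$. Lemma \ref{lem:bern} and (\ref{eq:logP}) give, for $|\ell-\ell_0|\le\rho$,
\[
-(\log f)''\le\frac n{\rho^2}+Ck\Big(\frac n{r^2}+\frac{\sqrt n}{r\rho}\Big)+\frac{12n}{r^2}+\frac{4n}{r\rho}\le\frac{Cn}{\rho^2}.
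\]
In the last step we used $k\le4/b^2$, $\rho\le br$ and $b\sqrt n\ge1$. Consequently, for $0\le v\le\rho/\sqrt n$,
\[
f(\ell_0)\le C\sqrt{f(\ell_0+v)f(\ell_0-v)}\le C\big(f(\ell_0+v)+f(\ell_0-v)\big).
\]
Averaging over $v$ gives $f(\ell_0)\le C\sqrt n\,\rho^{-1}\int_0^{\pi R}f$. Now integrate over $\ell_0\in I$ and use (\ref{eq:length}).
\end{proof}

The next lemma shows that the balls which are not transversal carry little weight.

\begin{lem}\label{lem:tangent}
Let $y\in\R^n$, and let $Y$ be a linear subspace of dimension at most $2k$. Then the sum of $a_\beta P_\beta(y)$, over all $\beta$ with $y\in T_\beta$ and $\dist(o_\beta-y,Y)<r_\beta/10$, is at most
\[
\zeta=2n\cdot17^{2k}e^{-n/160}.
\]
\end{lem}

\begin{proof}
Fix a $\frac18$-dense subset $\mathcal N$ of the unit sphere of $Y$ with at most $17^{2k}$ points. Take $\beta$ as in the statement, and drop the subscript. By (\ref{eq:onT}),
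\[
(x-y)\cdot(o-y)=r^2\big(2\sigma(y)^2-\delta(y)\big)\ge0.95r^2.
\]
Since $|x-y|\le2r$, the projection $v$ of $o-y$ onto $Y$ satisfies $(x-y)\cdot v\ge0.75r^2$, and $|v|\le r$. So some $\nu\in\mathcal N$ has $(x-y)\cdot\nu\ge r/2$. Let $h$ be the integer power of $2$ in $(r/16,r/8]$. Then $y+h\nu\in U_\beta$ and
\[
|x-y-h\nu|^2\le|x-y|^2-hr+h^2\le\Big(1-\frac1{80}\Big)|x-y|^2.
\]
Hence $P_\beta(y)\le e^{-n/160}P_\beta(y+h\nu)$. All the balls in question contain $y$, so by (iii) at most $2n$ values of $h$ occur. It remains to apply (i) at each of the points $y+h\nu$.
\end{proof}

We come to the main estimate. For each $\beta$ in the family put
\[
\Phi_\beta=\sum_{\gamma:\ r_\gamma\le r_\beta}a_\gamma P_\gamma\one_{T_\gamma}.
\]

\begin{lem}\label{lem:moment}
If $C_0$ is large enough, then for every $\beta$, with $\mu$ as in Lemma \ref{lem:slab},
\[
\int_{T_\beta}\Phi_\beta^k\le(50\mu)^k\big(|T_\beta|+b^n|B_\beta|\big).
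\]
\end{lem}

\begin{proof}
Since $\Phi_\beta\le1$, we may assume that $\mu\le1$. By (\ref{eq:range}),
\begin{equation}\label{eq:mu}
\mu\ge\frac1{b\sqrt n}\ge\frac12\sqrt{\frac kn},\qquad\text{so that}\qquad(2\mu)^k\ge\Big(\frac kn\Big)^{k/2}\ge e^{-n}.
\end{equation}
List the $\gamma$ with $r_\gamma\le r_\beta$ in order of non-increasing radius. Let $s\mapsto\gamma(s)$, $0\le s\le S$, be the step function which runs through this list and spends time $a_\gamma$ at $\gamma$. Put
\[
g_s=P_{\gamma(s)}\one_{T_{\gamma(s)}},\qquad G_s=\int_0^sg_u\,du,\qquad H_s=\int_0^s\widetilde P_{\gamma(u)}\,du.
\]
Then $G_S=\Phi_\beta$ and $0\le G_s\le H_s\le1$. Moreover $H_s$ has the form required in Lemma \ref{lem:bern}, with $r=r_{\gamma(s)}$. The Lipschitz function
\[
Z(s)=\int_{T_\beta}e^{-kH_s}(\mu+G_s)^k\,dy
\]
satisfies $Z(0)=\mu^k|T_\beta|$ and, for almost every $s$,
\begin{equation}\label{eq:Zprime}
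Z'(s)\le k\int_{T_\beta}(\mu+G_s)^{k-1}e^{-kH_s}\big(g_s-\mu\widetilde P_{\gamma(s)}\big)\,dy.
\end{equation}
For $\bs=(s_1,\dots,s_i)$ write $W_\bs=\one_{T_\beta}g_{s_1}\cdots g_{s_i}$. Then
\begin{equation}\label{eq:expand}
\one_{T_\beta}(\mu+G_s)^{k-1}=\sum_{i=0}^{k-1}\binom{k-1}i\mu^{k-1-i}\int_{[0,s]^i}W_\bs\,d\bs,
\end{equation}
where for $i=0$ the integral means $\one_{T_\beta}$.

Let $L_\bs$ be the affine hull of the poles of $\beta,\gamma(s_1),\dots,\gamma(s_i)$, and let $r_\bs$ be the least of the radii of these balls. Then $\dim L_\bs\le2k-1$. The orbits of the group of isometries which fix $L_\bs$ pointwise decompose $\R^n\setminus L_\bs$ into spheres. The orbit through $y$ has radius $\dist(y,L_\bs)$ and codimension at most $2k$. The function $W_\bs$ depends only on the distances to the poles, so it is constant on each orbit. Put
\[
N_\bs=\{y:\dist(y,L_\bs)<\e br_\bs\}.
\]
Let $Q_{\bs,s}$ be the set of $y\notin L_\bs$ at which $\gamma(s)$ is not transversal to the orbit through $y$.

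If $\bs\in[0,s]^i$, then $r_{\gamma(s)}\le r_\bs$. So Lemma \ref{lem:slab} applies to $\gamma(s)$ and $H_s$ on every orbit outside $N_\bs$. Integrating over the orbits, we obtain
\begin{equation}\label{eq:orbits}
\int W_\bs e^{-kH_s}\big(g_s-\mu\widetilde P_{\gamma(s)}\big)\,dy\le\int W_\bs\,g_s\big(\one_{N_\bs}+\one_{Q_{\bs,s}}\big)\,dy.
\end{equation}
For fixed $\bs$ and $y$ we have $\int_0^Sg_s(y)\,ds\le1$. Lemma \ref{lem:tangent}, with $Y$ the normal space of the orbit at $y$, gives $\int_0^Sg_s(y)\one_{Q_{\bs,s}}(y)\,ds\le\zeta$. We insert (\ref{eq:expand}) and (\ref{eq:orbits}) in (\ref{eq:Zprime}), enlarge $[0,s]^i$ to $[0,S]^i$, and integrate in $s$. The result is
\begin{equation}\label{eq:ZS}
Z(S)\le\mu^k|T_\beta|+k(1+\mu)^{k-1}\max_{0\le i<k}X_i+k\zeta\int_{T_\beta}(\mu+G_S)^{k-1}dy,
\end{equation}
where
\[
X_i=\int_{[0,S]^i}\int_{N_\bs}W_\bs\,dy\,d\bs.
\]

Since $H_S\le1$ and $\mu^{-1}\le\sqrt n$, the last term of (\ref{eq:ZS}) is at most
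\[
k\zeta\sqrt n\,e^kZ(S)\le2n^3\exp\Big(\frac{27n}{C_0}-\frac n{160}\Big)Z(S).
\]
By (\ref{eq:range}) we have $n\ge2C_0$. We can therefore fix $C_0$ so large that this is at most $\frac12Z(S)$.

To estimate $X_i$, fix $\bs$. Write $\gamma_l=\gamma(s_l)$, $\Pi_\bs=P_{\gamma_1}\cdots P_{\gamma_i}$ and $\rho=br_\bs/10$. Suppose that $W_\bs(y)>0$. By (\ref{eq:onT}), the ball $B(y,\rho)$ lies in $B(z_\beta,3br_\beta)$ and in every $U_{\gamma_l}$, and $|y-x_{\gamma_l}|\ge r_\bs$. We apply Jensen's inequality to the exponential and then to the logarithm, and get
\[
\frac1{v_n\rho^n}\int_{B(y,\rho)}\Pi_\bs\ \ge\ \prod_{l=1}^i\frac1{v_n(|y-x_{\gamma_l}|^2+\rho^2)^{n/2}}\ \ge\ e^{-nkb^2/200}\,\Pi_\bs(y)\ \ge\ e^{-n}W_\bs(y).
\]
Let $d=\dim L_\bs\le n/2$. The product of the unit balls of $\R^d$ and $\R^{n-d}$ lies in a ball of radius $\sqrt2$. So for every $z$,
\[
|B(z,\rho)\cap N_\bs|\le v_d\rho^d\,v_{n-d}(10\e\rho)^{n-d}\le(20\e)^{n/2}v_n\rho^n.
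\]
By Fubini's theorem,
\[
\int_{N_\bs}W_\bs\,dy\le e^n(20\e)^{n/2}\int_{B(z_\beta,3br_\beta)}\Pi_\bs(z)\,dz.
\]
Property (i) gives $\int_{[0,S]^i}\Pi_\bs(z)\,d\bs\le1$. Using $\e=10^{-5}$ and (\ref{eq:mu}), we find
\[
X_i\le\big(3e\sqrt{20\e}\big)^nb^n|B_\beta|\le e^{-n}b^n|B_\beta|\le(2\mu)^kb^n|B_\beta|.
\]
Since $k(1+\mu)^{k-1}\le4^k$, (\ref{eq:ZS}) now yields $Z(S)\le2(8\mu)^k(|T_\beta|+b^n|B_\beta|)$. Finally $\int_{T_\beta}\Phi_\beta^k\le e^kZ(S)$.
\end{proof}

\noindent
{\bf Proof of Theorem 1.} We first show that for every admissible weight of mass $N>0$ and every measurable set $E$,
\begin{equation}\label{eq:sets}
\sum_\beta a_\beta\frac{|E\cap B_\beta|}{|B_\beta|}\le CN\alpha\Big(\frac{|E|}N\Big).
\end{equation}
Write $|E|=b^nN$. The left side is at most $N$, so by (\ref{eq:alpha}) we may assume that $0<b^2\le\frac12$. Let $\kappa,\Lambda$ be as in (\ref{eq:cap}), so that $\kappa\Lambda|E|\le CN\alpha(b^n)$. We split each $B_\beta$ into parts. It suffices to bound the contribution of each kind of part by $CN\alpha(b^n)$ or by $C\kappa\Lambda|E|$.

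The parts $B_\beta\cap\{\xi_\beta\le b\}$ contribute at most $N\alpha(b^n)$, by (\ref{eq:basic}). The parts $B_\beta\setminus U_\beta$ contribute at most $(1.3)^n|E|$, by (ii). This is at most $C\kappa\Lambda|E|$, because $\kappa\Lambda\ge2^{n/2}/(1+\sqrt n)$. The rest of $B_\beta$ is the disjoint union of the sets
\[
B_{\beta,j}=\Big\{y\in B_\beta\cap U_\beta:\ \xi_\beta>b,\ \ \frac{j-1}n\le\xi_\beta^2+\delta_\beta-b^2<\frac jn\Big\},\qquad j=1,2,\dots
\]
On $B_{\beta,j}$ we have $\sigma_\beta^2\le1-b^2-\frac{j-1}n\le(1-b^2)e^{-(j-1)/n}$. So (\ref{eq:basic}) gives
\begin{equation}\label{eq:layer}
\frac1{|B_\beta|}\le\Lambda e^{-(j-1)/2}P_\beta\qquad\text{on }B_{\beta,j}.
\end{equation}
Let $J=\lfloor nb^2/50\rfloor$ if $nb^2\ge C_0$, and $J=0$ otherwise. In both cases $e^{-J/2}\le C\kappa$. By (\ref{eq:layer}) and (i), all the sets $B_{\beta,j}$ with $j>J$ together contribute at most $\Lambda e^{-J/2}|E|\le C\kappa\Lambda|E|$.

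Now let $1\le j\le J$ and take $\eta=j/n$. Then (\ref{eq:range}) holds, $B_{\beta,j}\subseteq T_\beta$, and $\mu=C_2j/(b\sqrt n)\le Cj\kappa$. By (\ref{eq:basic}) and (\ref{eq:alpha}),
\[
|T_\beta|+b^n|B_\beta|\le2\Big(1+\frac j{nb^2}\Big)^{n/2}\alpha(b^n)|B_\beta|\le2e^{j/(2b^2)}\alpha(b^n)|B_\beta|.
\]
Put $\theta=50\mu e^{j/3}$. As $k\ge3/b^2$ and $b^2\le\frac12$, Lemma \ref{lem:moment} and Chebyshev's inequality give
\[
|T_\beta\cap\{\Phi_\beta>\theta\}|\le2e^{-j/b^2}e^{j/(2b^2)}\alpha(b^n)|B_\beta|\le2e^{-j}\alpha(b^n)|B_\beta|.
\]
So the sets $B_{\beta,j}\cap\{\Phi_\beta>\theta\}$ contribute at most $2e^{-j}N\alpha(b^n)$. On the other hand, for every $y$,
\[
\sum_{\beta:\ \Phi_\beta(y)\le\theta}a_\beta P_\beta(y)\one_{T_\beta}(y)\le\theta.
\]
Indeed, if $\beta'$ has the largest radius among the indices of this sum, then the sum is at most $\Phi_{\beta'}(y)$. By (\ref{eq:layer}), the sets $B_{\beta,j}\cap\{\Phi_\beta\le\theta\}$ therefore contribute at most
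\[
\Lambda e^{-(j-1)/2}\theta|E|\le Cje^{-j/6}\kappa\Lambda|E|.
\]
Both bounds are summable in $j$, and (\ref{eq:sets}) follows.

Let now $t=v_n|x|^n$ and $0<\lambda<(M\phi)^*(t)$. The set $\{M\phi>\lambda\}$ has measure greater than $t$. It is the union of the open balls on which the average of $|\phi|$ exceeds $\lambda$, so finitely many of these cover a set of measure greater than $t$. We apply Lemma \ref{lem:weight} to them. After multiplying the $a_\beta$ by a factor at most $1$, we have an admissible weight of mass $N=ct$, where $c\le1$. Put $E_s=\{|\phi|>s\}$. By (\ref{eq:sets}) and (\ref{eq:alpha}),
\begin{align*}
\lambda&\le\frac1N\sum_\beta\frac{a_\beta}{|B_\beta|}\int_{B_\beta}|\phi|=\frac1N\int_0^\infty\sum_\beta a_\beta\frac{|E_s\cap B_\beta|}{|B_\beta|}\,ds\\
&\le C\int_0^\infty\alpha\Big(\frac{|E_s|}t\Big)\,ds=C\int_0^1\phi^*(tu)w(u)\,du.
\end{align*}
Letting $\lambda$ increase to $(M\phi)^*(t)$ and using (\ref{eq:polar}), we obtain (\ref{eq:main}). \hfill$\square$

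\begin{cor}\label{cor:norm}
There are absolute constants $c,C,C'>0$ such that, for all $n\ge1$ and $1<p<\infty$,
\[
c\,p'\gamma_p^{\,n}\le A_{n,p}\le\|M\|_{L^p(\R^n)\to L^p(\R^n)}\le CA_{n,p}\le C'p'\gamma_p^{\,n},
\]
where $A_{n,p}$ and $\gamma_p$ are given by (\ref{eq:A}).
\end{cor}

\begin{proof}
By (\ref{eq:polar}), $A_{n,p}=\int_0^1u^{-1/p}w(u)\,du$. Theorem 1 and Minkowski's inequality give
\[
\|M\phi\|_p\le C\int_0^1\Big(\int_0^\infty\phi^*(tu)^p\,dt\Big)^{1/p}w(u)\,du=CA_{n,p}\|\phi\|_p.
\]
The norm is at least $A_{n,p}$ by Theorem C. Put $a=1/p'$, and let $d\theta$ be the normalized measure on $S^{n-1}$. The definition of $w$ gives
\[
A_{n,p}=2^np'\int_{S^{n-1}}(\theta_1)_+^{an}\,d\theta
=2^{n-1}p'\,\frac{\Gamma\big(\frac n2\big)\,\Gamma\big(\frac{an+1}2\big)}{\sqrt\pi\,\Gamma\big(\frac{(1+a)n}2\big)}.
\]
By Stirling's formula, and with absolute constants, $\Gamma(z)$ is comparable to $z^{z-1/2}e^{-z}$ for $z\ge\frac12$, and $\Gamma(z+\frac12)$ is comparable to $z^ze^{-z}$ for $z>0$. Hence $A_{n,p}$ is comparable to $p'\big(4a^a(1+a)^{-1-a}\big)^{n/2}=p'\gamma_p^{\,n}$.
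\end{proof}

\begin{rem}
Since (\ref{eq:main}) is a pointwise inequality, it applies beyond $L^p$. Between any two rearrangement invariant function spaces on $\R^n$, the norm of $M$ is at most $C$ times the norm of its restriction to symmetric decreasing functions, with the constant $C$ of Theorem 1. For example, for $1<p<\infty$ the weak type $(p,p)$ norm of $M$ lies between $\|w\|_{p'}$ and $C\|w\|_{p'}$. The upper bound comes from H\"older's inequality in (\ref{eq:polar}), and the lower bound from the function $\phi(x)=w(v_n|x|^n)^{p'-1}$.
\end{rem}

\end{document}
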